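\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}

\begin{document}
\title{Quantization of volume growth on manifolds with densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Munteanu and Wang showed that a complete noncompact $n$-manifold with $\Ric_f\ge\frac12$ and $|\nabla f|^2\le f$ has volume growth between linear and Euclidean. Under the same hypotheses we prove that the largest volume of a ball of radius $R$ is $R^{k+o(1)}$ for an integer $k\neq n-1$. We also determine all possible orders of growth about a fixed point: they form the set $[1,n-2]\cup\{n\}$, and order $n$ forces Euclidean growth. The results apply to every noncompact gradient shrinking Ricci soliton, with no assumption on its curvature.
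\end{abstract}

\maketitle

\section{Introduction}

A smooth function $f$ on a complete connected Riemannian manifold $(M^n,g)$ determines a measure $e^{-f}dv$, an operator $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$ that is symmetric for this measure, and the Bakry--\'Emery tensor $\Ric_f=\Ric+\nabla^2f$. A lower bound on $\Ric_f$ gives strong control of the weighted measure, for instance through the logarithmic Sobolev inequality of \cite{BE}. It says much less about the Riemannian volume, which is the subject of this paper.

The motivating examples are the gradient shrinking Ricci solitons, $\Ric_f=\frac12 g$, which model singularities of the Ricci flow. Their scalar curvature $S$ is nonnegative \cite{Ch}, and $f$ can be normalized so that $S+|\nabla f|^2=f$. They therefore satisfy
\begin{equation}\label{C}
\Ric_f\ge\tfrac12\qquad\text{and}\qquad|\nabla f|^2\le f .
\end{equation}
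Cao and Zhou \cite{CZ} (see also \cite{M}) proved that shrinking solitons have at most Euclidean volume growth. Munteanu and Wang \cite{MW} found that \eqref{C} alone implies
\begin{equation}\label{MWvol}
c\,R\le\Vol(B_p(R))\le C\,R^n\qquad(R\ge1)
\end{equation}
when $M$ is noncompact. Both extremes are attained, and this leaves the question of what can happen in between. The model solitons $\bR^n$ and $S^{n-k}\times\bR^k$, $k\le n-2$, realize the integers from $1$ to $n$ other than $n-1$. Our main result says that \eqref{C} forces this pattern, provided the center of the ball is allowed to move. Put
\[
V(R):=\sup_{x\in M}\Vol(B_x(R)).
\]

\begin{theorem}\label{A}
Let $(M,g,e^{-f}dv)$ be complete and noncompact, of dimension $n\ge2$, and assume \eqref{C}. Then there are an integer $k$ with $1\le k\le n$ and $k\ne n-1$, and a constant $c>0$, with the following properties.
\begin{enumerate}
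\item For every $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
c\,R^k\le V(R)\le C_\varepsilon R^{k+\varepsilon}\qquad\text{for all }R\ge1 .
\]
\item If $k=n$, then $\liminf_{R\to\infty}R^{-n}\Vol(B_p(R))>0$ for every $p\in M$.
\item If the scalar curvature has a positive lower bound, then $k\le n-2$.
\end{enumerate}
\end{theorem}

For a fixed center the exponent need not be an integer, but the gap below $n$ remains, and it is the only gap.

\begin{theorem}\label{B}
Under the hypotheses of Theorem \ref{A}, either $\Vol(B_p(R))\asymp R^n$ for $R\ge1$, or
\[
\Vol(B_p(R))\le C_\varepsilon R^{n-2+\varepsilon}\qquad\text{for all }\varepsilon>0,\ R\ge1 .
\]
Conversely, for every $\alpha\in[1,n-2]\cup\{n\}$ there is a complete $n$-dimensional space satisfying \eqref{C} with $\Vol(B_p(R))\asymp R^\alpha$.
\end{theorem}

We compare these statements with earlier work. Under \eqref{C}, the upper bound in \eqref{MWvol} was sharpened in \cite{CRZ}, but we know of no previous restriction on the exponent beyond \eqref{MWvol}. For K\"ahler shrinking solitons the order of growth is an even integer, by the work of Li and Zhang \cite{LZ} and Zhang \cite{Z}, which uses their algebraic structure. For general shrinking solitons, the integral curvature estimates of Li and Wang \cite{LW} show that growth which is not Euclidean is $O(R^{n-1+\varepsilon})$; see \cite[Proposition 2.1]{Z}. Fang and Li \cite{FL} proved that a closed Ricci flow which loses all of its volume at time $0$ has volume $O(|t|^{1-\varepsilon})$. For solitons, the dichotomy in Theorem \ref{B} is the counterpart of their theorem. The results of \cite{LW,FL} rest on Bamler's regularity theory \cite{B1,B2}, which needs the Ricci flow equation and is not available under the inequalities \eqref{C}. The integrality in Theorem \ref{A}(1) appears to be new for solitons as well.

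Part (3) is an analogue of Gromov's conjecture that $\Ric\ge0$ and $S\ge1$ imply $V(R)\le CR^{n-2}$. That conjecture was recently proved by Antonelli \cite{A}, Ge \cite{Ge}, and Kong and Zhu \cite{KZ}. Here the Ricci curvature may be unbounded in both directions, but our argument loses a factor $R^\varepsilon$.

\begin{question}
Does Theorem \ref{A}(1) hold with $\varepsilon=0$?
\end{question}

The proof follows the heat flow of $\Delta_f$, but measures entropy with respect to the \emph{unweighted} volume. The basic estimate, Theorem \ref{ent}, bounds the entropy of the heat kernel and its logarithmic Sobolev deficit uniformly in the pole. The deficit decreases in time, so each heat kernel is almost self-similar at most times. A ball of volume $R^{k-1+\varepsilon}$ contains enough poles to produce $k$ almost parallel gradient fields, and these in turn produce balls of volume $cR^k$. This gives the integrality. The Bochner formula shows that $k\ne n-1$, and a degree argument treats the case $k=n$.

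Several ideas are borrowed. The function $w$ of Section \ref{HF} imitates Perelman's Harnack quantity \cite{P}. The passage from several almost self-similar kernels to a splitting is the cone splitting principle, as used in \cite{B2}. Conditional covariances were used to study the Gaussian logarithmic Sobolev deficit in \cite{LNP,ELS}. The use of heat kernel entropy for volume growth, and of the Bochner formula to exclude codimension one, is in the spirit of \cite{A,Ge,KZ}.

Section \ref{HF} collects estimates for the heat flow, and Section \ref{EB} proves the entropy bound. In Section \ref{AS} we construct the almost parallel fields, and in Section \ref{VL} we derive volume lower bounds from them. Section \ref{EG} treats the case $k=n$, proves both theorems, and gives the examples.

\section{\label{HF}Heat flow and entropy}

From now on $M$ is as in Theorem \ref{A}. We may assume that $M$ is oriented, since passing to a double cover preserves \eqref{C} and changes volumes of balls by a factor of at most $2$. Fix $p\in M$ and write $r=d(p,\cdot)$. Besides \eqref{MWvol}, we use the following consequences of \cite[Proposition 4.2 and Lemma 5.2]{MW}:
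\begin{equation}\label{MWf}
|2\sqrt f-r|\le C,\qquad \Vol(B_x(1))\ge e^{-C(1+r(x))}.
\end{equation}

\subsection{Preliminary estimates}

Let $m$ be the constant multiple of the Riemannian volume for which $\nu=e^{-f}m$ is a probability measure. Let $P_s=e^{s\Delta_f}$. For a probability measure $\mu$ we write $\mu_s=\mu P_s$, and $\mu_{x,s}=\delta_xP_s$. Relative entropy is denoted by $D(\cdot\|\cdot)$, and
\[
\Ent_\mu(h)=\int h\ln h\,d\mu-\int h\,d\mu\,\ln\int h\,d\mu,\qquad W(\mu)=\iint d^2\,d\mu\,d\mu .
\]

We recall some standard consequences of $\Ric_f\ge\frac12$; see \cite{BGL,BL,W}. First, $P_s1=1$ and
\begin{gather}
|\nabla P_sh|\le e^{-s/2}P_s|\nabla h|,\qquad 2s|\nabla P_sh|^2\le P_s(h^2),\label{grad}\\
D(\mu_{x,s}\|\mu_{y,s})\le\frac{d^2(x,y)}{4(e^s-1)}.\label{logH}
\end{gather}
Second, the measures $\mu=\nu$ and $\mu=\mu_{x,s}$ satisfy the logarithmic Sobolev, Poincar\'e and $L^1$ Poincar\'e inequalities
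\begin{equation}\label{LSI}
\begin{gathered}
\Ent_\mu(h^2)\le4\int|\nabla h|^2d\mu,\qquad \Var_\mu(h)\le2\int|\nabla h|^2d\mu,\\
\int\Big|h-\int h\,d\mu\Big|\,d\mu\le C\int|\nabla h|\,d\mu,
\end{gathered}
\end{equation}
with a universal constant $C$. Third, for $h>0$ and $q>1$, Wang's Harnack inequality and the reverse logarithmic Sobolev inequality give
\begin{equation}\label{Wang}
(P_th)^q(y)\le\frac{C(q,t)}{\nu(B_y(1))}\int h^q d\nu,\qquad
t|\nabla\ln P_th|^2\le\frac{P_t(h\ln h)}{P_th}-\ln P_th .
\end{equation}

The next lemma is Bamler's variance bound \cite{B1}, adapted to our setting.

\begin{lemma}\label{conc}
For all $x,y\in M$ and $s>0$,
\begin{equation}\label{var}
\iint d^2\,d\mu_{x,s}\,d\mu_{y,s}\le e^{-s}d^2(x,y)+C(n)(1-e^{-s}).
\end{equation}
Moreover, there is a point $z=z(x,s)$ such that every probability measure $\omega$ satisfies
\begin{equation}\label{tal}
\int d^2(z,\cdot)\,d\omega\le C(n)\big(1+D(\omega\|\mu_{x,s})\big).
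\end{equation}
\end{lemma}

\begin{proof}
Apply the second variation formula along a minimizing geodesic of length $d$, with the test functions $\sin\frac{\pi t}{2d}$ and $\cos\frac{\pi t}{2d}$. Adding the two results and the drift terms gives
\[
(\Delta_f^x+\Delta_f^y)\,d\le\frac{(n-1)\pi^2}{4d}-\int_0^d\Ric_f(\gamma',\gamma').
\]
Hence $(\Delta_f^x+\Delta_f^y)d^2\le C(n)-d^2$ weakly on $M\times M$. The right side of \eqref{var} is thus a nonnegative supersolution of the heat equation, and it dominates the minimal solution, which is the left side.

By \eqref{var} we can choose $z$ with $\int d^2(z,\cdot)\,d\mu_{x,s}\le C(n)$. The logarithmic Sobolev inequality implies Gaussian concentration, so $\int e^{c\,d^2(z,\cdot)}d\mu_{x,s}\le C(n)$. The variational formula for relative entropy now gives \eqref{tal}.
\end{proof}

\subsection{Entropy and deficit}

For a probability measure $\mu=u\nu=\rho\,m$ we put
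\[
\psi=\ln u,\qquad \ell=-\ln\rho=f-\psi,
\]
and define its \emph{entropy} and its \emph{deficit} by
\[
H(\mu)=\int\ell\,d\mu=\int f\,d\mu-D(\mu\|\nu),\qquad \cE(\mu)=\int(|\nabla\psi|^2-\psi)\,d\mu .
\]
By \eqref{LSI}, $\cE\ge0$.

Now let $\mu$ be any compactly supported probability measure, and let $u,\rho,\psi,\ell$ refer to $\mu_s$. We write $H(s)$ and $\cE(s)$ for the entropy and deficit of $\mu_s$. Define
\begin{equation}\label{w}
w=|\nabla\psi|^2-\psi-2\,\frac{\Delta_fu}{u}=\ell-|\nabla\ell|^2-2\Delta\psi-(f-|\nabla f|^2).
\end{equation}
The first expression shows that $\int w\,d\mu_s=\cE(s)$.

\begin{lemma}\label{evol}
For $s>0$ the density $\rho$ tends to zero at infinity. The functions $H$, $\cE$ and $D=D(\mu_s\|\nu)$ are locally absolutely continuous, and
\begin{equation}\label{der}
H'=-\int\Delta\psi\,d\mu_s,\qquad \cE'\le-2\int|\nabla^2\psi|^2d\mu_s,\qquad D'=-D-\cE .
\end{equation}
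For bounded Lipschitz functions $\phi,h$ and $0<t<s$,
\begin{gather}
\Big|\int\phi\,w_s\,d\mu_s-\int(P_t\phi)\,w_{s-t}\,d\mu_{s-t}\Big|\le\sup|\phi|\,\big(\cE(s-t)-\cE(s)\big),\label{duh}\\
\int h^2w\,d\mu_s+4\int|\nabla h|^2d\mu_s\ge0.\label{wpos}
\end{gather}
\end{lemma}

\begin{proof}
We first check integrability, for times in a compact subset of $(0,\infty)$. Let $u_{x,t}=d\mu_{x,t}/d\nu$, so that $u_{x,2t}(y)=\int u_{x,t}u_{y,t}\,d\nu$. By \eqref{Wang} with $q=2$ and \eqref{MWf}, we have $\int u_{y,t}^2d\nu\le e^{f(y)+C(1+r(y))}$. By Jensen's inequality and \eqref{logH}, we have $u_{x,2t}(y)\ge e^{-d^2(x,y)/4t}$. Hence
\[
e^{-C(1+r^2)}\le u\le e^{f/2+C(1+r)},
\]
and $\rho$ has Gaussian decay. Next, Jensen's inequality gives $P_t(u\ln u)/P_tu\le2\ln(P_t(u^{3/2})/P_tu)$. We bound $P_t(u^{3/2})$ by \eqref{Wang} with $q=4/3$. The second part of \eqref{Wang} then gives $|\nabla\psi|\le C(1+r)$.

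We have $(\partial_s-\Delta_f)(u\psi)=-u|\nabla\psi|^2$, and the Bochner formula gives
\begin{gather*}
(\partial_s-\Delta_f)\big(u|\nabla\psi|^2-u\psi\big)=-2uQ,\\
Q=|\nabla^2\psi|^2+(\Ric_f-\tfrac12g)(\nabla\psi,\nabla\psi).
\end{gather*}
The gradient of $u|\nabla\psi|^2-u\psi$ is at most $Cu(1+r)^3(1+|\nabla^2\psi|)$. Testing against the square of a distance cutoff and absorbing the Hessian term shows that $uQ$ is integrable in space and time. All cutoff errors then vanish in the limit. This proves $\cE'=-2\int Q\,d\mu_s$ and the formula for $D'$, as well as $H'=-\int\langle\nabla\ell,\nabla\psi\rangle d\mu_s=-\int\Delta\psi\,d\mu_s$.

Testing instead against $P_{s-s'}\phi$ at time $s'$ gives \eqref{duh}, because $\Delta_fu\in L^2(\nu)$ evolves by the semigroup. Finally, the logarithmic Sobolev inequality for $\nu$, applied to $h\sqrt u$, says that the left side of \eqref{wpos} is at least $\Ent_{\mu_s}(h^2)\ge0$.
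\end{proof}

If $\mu$ also has bounded density, then $\liminf_{s\to0}H(s)\ge H(\mu)$. Indeed, $D(\mu_s\|\nu)\le D(\mu\|\nu)$, and $\int f\,d\mu_s$ is lower semicontinuous at $s=0$.

We now use the hypothesis $|\nabla f|^2\le f$. Integrating \eqref{w} gives
\begin{equation}\label{key}
\cE+\int|\nabla\ell|^2d\mu_s\le H-2\int\Delta\psi\,d\mu_s
\end{equation}
whenever $\nabla^2\psi\in L^2(\mu_s)$. In particular, $\cE\le H+2H'$ for almost every $s$.

\begin{proposition}\label{mono}
The function $e^{s/2}H(s)$ is nondecreasing, and $\cE(s)\le H(s)+2n/s$.
\end{proposition}

\begin{proof}
The first claim follows from $H+2H'\ge0$. For the second, let $y=\cE-H$, so that $y\le2H'$. Where $y>0$, \eqref{der} gives $y'\le-\frac2n(H')^2-H'\le-\frac{y^2}{2n}$. Hence $y\le 2n/s$.
\end{proof}

\begin{lemma}\label{loc}
For each compact set $K$ there is $C_K$ such that $\{P_s1_K\ge\frac12\}\subset B_p(C_Ke^{s/2})$ for all $s>0$.
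\end{lemma}

\begin{proof}
Suppose that $P_s1_K(x)\ge\frac12$. Let $\mu$ be the normalized volume on $B_x(1)$, and let $\Phi(t)=\int f\,d\mu_t=H+D$. By \eqref{var} and \eqref{MWf}, $H(s)\le\Phi(s)\le C_K$. By \eqref{der} and \eqref{key},
\[
(\Phi+H)'=2H'-D-\cE\ge-\Phi .
\]
Proposition \ref{mono} and \eqref{MWf} then give
\[
\big(e^t(\Phi+H)\big)'\ge e^tH\ge e^{t/2}H(\mu)\ge-C(1+r(x))e^{t/2}.
\]
Integrating over $(0,s)$, we get $2C_Ke^s\ge\frac14r^2(x)-C(1+r(x))e^{s/2}$, and the lemma follows.
\end{proof}

Gross's argument \cite{G} yields a hypercontractive estimate for the unweighted volume.

\begin{lemma}\label{hyp}
For $h\ge0$, $t>0$ and $q=2e^{t/2}$, we have $\|P_th\|_{L^q(m)}\le\|h\|_{L^2(m)}$.
\end{lemma}

\begin{proof}
As in \cite[Section 5]{MW}, the logarithmic Sobolev inequality for $\nu$ and \eqref{C} give
\[
\Ent_m(\phi^2)\le\int(4|\nabla\phi|^2-2\phi^2\Delta f)\,dm
\]
for compactly supported $\phi$. Let $h\ge0$ solve the Dirichlet heat equation on a smooth bounded domain. Since $q\ge2$,
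\begin{align*}
\int h^{q-1}\Delta_fh\,dm&=-\frac{4(q-1)}{q^2}\int|\nabla h^{q/2}|^2dm+\frac1q\int h^q\Delta f\,dm\\
&\le-\frac1{2q}\Ent_m(h^q).
\end{align*}
The derivative of $\|h\|_{q(t)}$ has the sign of $q'q^{-2}\Ent_m(h^q)+\int h^{q-1}\Delta_fh\,dm$. This is nonpositive because $q'=q/2$. Now exhaust $M$.
\end{proof}

\section{\label{EB}Entropy bound for the heat kernel}

A subscript $x$ will indicate quantities attached to $\mu_{x,s}$. We also put
\[
a_x(s)=\Big(\int|\nabla^2\psi_x|^2d\mu_{x,s}\Big)^{1/2}.
\]
We bound $H_x$ by comparing a mixture of heat kernels with its components.

Let $\mu$ be compactly supported. Let $X$ have law $\mu$, and given $X$ let $Y$ have law $\mu_{X,s}$. Write $\bar H=\int H_x\,d\mu$ and $\bar\cE=\int\cE_x\,d\mu$. The mutual information of $X$ and $Y$ is
\[
I(s)=H(s)-\bar H(s)=\int D(\mu_{x,s}\|\mu_s)\,d\mu(x).
\]
By \eqref{logH} and convexity,
\begin{equation}\label{Ibd}
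0\le I(s)\le\frac{W(\mu)}{4(e^s-1)}.
\end{equation}
Let $\Gamma(y)$ be the covariance of the random vector $\nabla\ell_X(y)\in T_yM$ given $Y=y$. It is also the covariance of $\nabla\psi_X(y)$. Differentiating $u=\int u_x\,d\mu$ gives
\begin{equation}\label{cov}
\nabla\psi=\bE[\nabla\psi_X\,|\,Y],\qquad\nabla^2\psi=\bE[\nabla^2\psi_X\,|\,Y]+\Gamma .
\end{equation}
Put $J=\int\tr\Gamma\,d\mu_s=\bE|\nabla\psi_X|^2-\bE|\nabla\psi|^2$. Then the definitions and \eqref{der} give
\begin{equation}\label{IJ}
\bar\cE-\cE=J-I,\qquad I'=-J .
\end{equation}

\begin{theorem}\label{ent}
For every $s_0>0$ there is a constant $C$, independent of $x$, such that for $s\ge s_0$
\begin{gather}
|H_x(s)|+\cE_x(s)+\int_{s_0}^\infty a_x^2\le C,\label{e1}\\
\int(\ell_x^2+|\nabla\ell_x|^2)\,d\mu_{x,s}\le C(1+a_x(s)).\label{e2}
\end{gather}
\end{theorem}

\begin{proof}
Let $\mu=h^2\nu$ be a probability measure with $h$ Lipschitz and compactly supported. We claim that
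\begin{equation}\label{claim}
H(\mu)\le C+W(\mu)+\tfrac34\cE(\mu),
\end{equation}
with $C$ independent of $\mu$. The Fisher information $\int|\nabla\psi|^2d\mu_s$ does not exceed its initial value, by \eqref{grad}, and $D$ is lower semicontinuous. Since $\cE$ is nonincreasing, it follows that $\cE(s)\le\cE(\mu)$. Then \eqref{der} gives
\begin{equation}\label{Hprime}
\int_0^{1/2}|H'|\le\tfrac12\sqrt{n\,\cE(\mu)}.
\end{equation}

Let $y=1+\bar\cE$. By \eqref{IJ}, $y\le1+\cE+J=1+\cE+\bar H'-H'$. By \eqref{der}, applied to each kernel,
\[
\bar H'\le\sqrt{-\tfrac n2y'}\le\tfrac12y-\tfrac n4(\ln y)'.
\]
Combining the two inequalities gives $\bar H'\le1+\cE+|H'|-\frac n2(\ln y)'$. Hence, for $0<t<\frac12$,
\begin{equation}\label{Hbar}
\bar H(\tfrac12)\le\bar H(t)+\tfrac n2\ln y(t)+\tfrac12+\tfrac12\cE(\mu)+\tfrac12\sqrt{n\,\cE(\mu)}.
\end{equation}

For $x\in\supp\mu$, \eqref{var} provides a point $z$ with $\int d^2(z,\cdot)\,d\mu_{x,t}\le C(n)t$. These points stay in a compact set as $t\to0$. By Jensen's inequality and \eqref{MWvol}, for all sufficiently small $t$,
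\[
H_x(t)\le C(n)+\ln\int e^{-d^2(z,\cdot)/t}dm\le C+\tfrac n2\ln t .
\]
How small $t$ must be depends on $\mu$, but $C$ does not. Proposition \ref{mono} then gives $y(t)\le2n/t$ for small $t$. So the first two terms on the right of \eqref{Hbar} have sum at most $C$. Finally,
\[
H(\mu)\le\bar H(\tfrac12)+I(\tfrac12)+\int_0^{1/2}|H'|,
\]
and \eqref{claim} follows from \eqref{Ibd}, \eqref{Hprime} and \eqref{Hbar}.

By a cutoff argument, \eqref{claim} holds also for $\mu=\mu_{x,s}$. Together with \eqref{var} and Proposition \ref{mono}, it gives
\[
-\frac{2n}s\le\cE_x(s)-\frac{2n}s\le H_x(s)\le C+\tfrac34\cE_x(s).
\]
This bounds $\cE_x$ and $|H_x|$, and \eqref{der} completes the proof of \eqref{e1}. Estimate \eqref{e2} follows from \eqref{key}, \eqref{e1} and the Poincar\'e inequality.
\end{proof}

As a consequence, heat kernels cannot concentrate on sets of small volume.

\begin{lemma}\label{UI}
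If the functions $h_i$ are uniformly bounded and tend to zero in $m$-measure, then $\sup_MP_t|h_i|\to0$ for each $t>0$.
\end{lemma}

\begin{proof}
It is enough to treat $h_i=1_{A_i}$ with $m(A_i)\to0$. Given $x$, use \eqref{e1} to choose $t'\in[t/3,2t/3]$ with $a_x(t')\le C(t)$. By \eqref{e2}, for all $K,\varepsilon>0$,
\[
P_t1_{A_i}(x)=\int P_{t-t'}1_{A_i}\,d\mu_{x,t'}\le\varepsilon+C(t)K^{-2}+e^Km\{P_{t-t'}1_{A_i}>\varepsilon\}.
\]
By Lemma \ref{hyp}, the last measure is at most $\varepsilon^{-2}m(A_i)$ once $m(A_i)<\varepsilon^2$.
\end{proof}

\section{\label{AS}Almost splitting}

From here on we work with sequences indexed by $i$. We usually omit the index and pass to subsequences freely, and $o(1)$ refers to $i\to\infty$.

A sequence $(x,s)=(x_i,s_i)$ is called \emph{stationary} if
\[
s\to\infty,\qquad a_x(s)\to0,\qquad \cE_x(s-T)-\cE_x(s)\to0\quad\text{for each }T>0 .
\]
Along such a sequence, $\ell_x$ inherits the gradient bound that we assumed for $f$.

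\begin{lemma}\label{stat}
Along a stationary sequence,
\[
\int|w_x-\cE_x(s)|\,d\mu_{x,s}\to0\qquad\text{and}\qquad\int(|\nabla\ell_x|^2-\ell_x)_+\,d\mu_{x,s}\to0 .
\]
In particular, by \eqref{e2}, the functions $|\nabla\ell_x|^2$ are uniformly integrable.
\end{lemma}

\begin{proof}
Fix $T>1$. For large $i$ there is $t\in[T,T+1]$ with $a_x(s-t)\le1$. Let $\mu'$ and $w'$ refer to the time $s-t$. By \eqref{w} and \eqref{e2}, $w'_+$ is bounded in $L^2(\mu')$. Since $\int w'd\mu'\ge0$, also $\int|w'|\,d\mu'\le C$.

Let $\phi$ be Lipschitz with $|\phi|\le1$, and set $\bar\phi=\int\phi\,d\mu_{x,s}$ and $h=P_t\phi-\bar\phi$. Then $|h|\le2$, $\int h\,d\mu'=0$, and $|\nabla h|\le Ce^{-T/2}$ by \eqref{grad}. From \eqref{wpos} and the Poincar\'e inequality,
\[
\int h^2|w'|\,d\mu'\le2\int h^2w'_+\,d\mu'+4\int|\nabla h|^2d\mu'\le Ce^{-T/2}.
\]
By \eqref{duh} and the Cauchy--Schwarz inequality,
\[
\int\phi\,(w_x-\cE_x(s))\,d\mu_{x,s}=\int(\phi-\bar\phi)\,w_x\,d\mu_{x,s}\le Ce^{-T/4}+o(1),
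\]
uniformly in $\phi$. This proves the first claim. The second follows from \eqref{w}, since $\cE_x\ge0$ and $|\nabla f|^2\le f$.
\end{proof}

For $k\ge1$, a \emph{$k$-frame} consists of $k+1$ stationary sequences $(x^0,s),\dots,(x^k,s)$ with the same times, and with the following property. Write $\ell_j=\ell_{x^j}$ and $\varphi_j=\ell_0-\ell_j$. There is a constant $L_0$ such that, on a set of $\mu_{x^0,s}$-measure at least $1/L_0$,
\begin{equation}\label{frame}
|\ell_j|\le L_0,\quad|\nabla\ell_j|\le L_0\quad(0\le j\le k),\qquad|\nabla\varphi_1\wedge\dots\wedge\nabla\varphi_k|\ge1/L_0 .
\end{equation}
Clearly $k\le n$, and a $k$-frame contains frames of every smaller size. The integer in Theorem \ref{A} will be the largest size of a frame.

\begin{proposition}\label{exist}
Let $k\ge1$ and $\kappa>k-1$. Suppose that there are $R_i\to\infty$ and probability measures $\mu=\mu_i$, each with compact support and bounded density, such that
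\[
W(\mu)\le R_i^2,\qquad H(\mu)\ge\kappa\ln R_i .
\]
Then there is a $k$-frame.
\end{proposition}

\begin{proof}
Fix $s_0>0$ with $\kappa':=e^{-s_0/2}\kappa>k-1$, and let $T=2\ln R_i$. Choose $s$ uniformly at random in $[s_0,T]$, and then $(X,Y)$ as in Section \ref{EB}. The symbols $\bP$ and $\bE$ refer to the triple $(s,X,Y)$.

\emph{Step 1: $\Gamma$ has $k$ eigenvalues of definite size.}
By \eqref{Ibd}, $I(T)$ is bounded. So \eqref{IJ} and \eqref{e1} give $\int_{s_0}^TJ=H(s_0)+O(1)$. By Proposition \ref{mono} and \eqref{der},
\[
H(s_0)\ge\tfrac12\kappa'T,\qquad 2\int_{s_0}^T\!\!\int|\nabla^2\psi|^2d\mu_s\,ds\le\cE(s_0)\le H(s_0)+C .
\]
Therefore
\[
\bE\tr(2\Gamma)\ge\kappa'-o(1),\qquad \bE|2\nabla^2\psi|^2\le\bE\tr(2\Gamma)+o(1).
\]
On the other hand, \eqref{cov} and \eqref{e1} give $\bE|\nabla^2\psi-\Gamma|^2\le\bE\,a_X(s)^2\le C/T$. Since $\tr\Gamma\le\sqrt n\,|\Gamma|$, it follows that $\bE|\Gamma|^2$ is bounded and that $\bE|2\Gamma|^2\le\bE\tr(2\Gamma)+o(1)$. If $c_1\ge\dots\ge c_n\ge0$ are the eigenvalues of $2\Gamma$, we conclude that
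\[
\bE\sum_j(2c_j-c_j^2)\ge\kappa'-o(1).
\]
Each term is at most $\min(1,2c_j)$, and $\kappa'>k-1$. Hence $k\le n$, and there is $\delta\in(0,1)$ with $\bP(c_k\ge2\delta)\ge2\delta$ for large $i$.

\emph{Step 2: exceptional poles contribute little to $\Gamma$.}
Call $(x,s)$ \emph{good} if $s\ge s_0+\sqrt T$ and
\[
a_x(s)+\cE_x(s-\sqrt T)-\cE_x(s)\le T^{-1/4}.
\]
By \eqref{e1} and the monotonicity of $\cE_x$, the pair $(X,s)$ is good with probability $1-O(T^{-1/4})$. Every sequence of good pairs is stationary, so the convergence in Lemma \ref{stat} is uniform over good pairs. Put $\xi=\nabla\ell_X(Y)$. Using \eqref{e2} for the remaining pairs, we get
\[
\bE\big(|\xi|^2-|\ell_X(Y)|\big)_+\to0,\qquad \bE\,\ell_X(Y)^2\le C .
\]
Let $\mathcal B_L$ be the event that $(X,s)$ is not good, or $|\ell_X(Y)|>L$, or $|\xi|>L$. Then for $L\ge1$,
\[
\bE|\xi|^2\le C,\qquad \bE\big[(1+|\xi|^2)1_{\mathcal B_L}\big]\le C/L+o(1).
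\]
By Markov's inequality we can choose first $L_1\ge1$ and then $L\ge L_1$ so that, for large $i$, the pair $(s,Y)$ satisfies the following with probability at least $\delta$:
\begin{equation}\label{sY}
c_k\ge2\delta,\qquad\bE\big[|\xi|^2\,\big|\,s,Y\big]\le\tfrac12L_1^2,\qquad\bE\big[(L_1+|\xi|)^21_{\mathcal B_L}\,\big|\,s,Y\big]\le\tfrac\delta4 .
\end{equation}

\emph{Step 3: choice of the poles.}
Given $(s,Y)$, let $X_0,\dots,X_k$ be independent samples from the conditional law of $X$, and let $\xi_j=\nabla\ell_{X_j}(Y)$. Suppose that \eqref{sY} holds. With conditional probability at least $\frac14$, the sample $X_0$ avoids $\mathcal B_L$ and $|\xi_0|\le L_1$. In that case, every affine subspace $A\subset T_YM$ of dimension less than $k$ through $\xi_0$ satisfies
\[
\delta\le\bE\big[d^2(\xi,A)\,\big|\,s,Y\big]\le\tfrac\delta2+4L^2\,\bP\big(\mathcal B_L^c,\ d^2(\xi,A)\ge\tfrac\delta4\,\big|\,s,Y\big).
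\]
Apply this successively to the affine spans of $\xi_0,\dots,\xi_{j-1}$. We find that, with probability at least some fixed $\delta'>0$, all the $X_j$ avoid $\mathcal B_L$ and
\[
|(\xi_0-\xi_1)\wedge\dots\wedge(\xi_0-\xi_k)|\ge(\delta/4)^{k/2}.
\]
Call this event $\mathcal G$.

Let $\omega$ be the conditional law of $Y$ given $(s,X_0,\dots,X_k)$. Its density with respect to $\mu_{X_0,s}$ is proportional to $\prod_{j\ge1}(u_{X_j}/u)$. By the logarithmic Sobolev inequality, \eqref{cov} and conditional independence,
\[
\bE\,D(\omega\|\mu_{X_0,s})\le\bE\Big|\sum_{j=1}^k\nabla(\psi_{X_j}-\psi)(Y)\Big|^2=k\,\bE\tr\Gamma\le C .
\]
So there is a value $(s,x^0,\dots,x^k)$ for which $D(\omega\|\mu_{x^0,s})\le4C/\delta'$ and the set $G$ of points $Y$ realizing $\mathcal G$ has $\omega(G)\ge\delta'/2$. The inequality
\[
\omega(G)\ln\frac1{\mu_{x^0,s}(G)}\le D(\omega\|\mu_{x^0,s})+\ln2
\]
bounds $\mu_{x^0,s}(G)$ from below, independently of $i$. We have obtained a $k$-frame.
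\end{proof}

Whenever a frame is given, we write $\mu=\mu_{x^0,s}=\rho\,m$, $\ell=\ell_0$ and $\psi=f-\ell$. Convergence in probability refers to $\mu$.

\begin{proposition}\label{split}
Given a $k$-frame, there are smooth maps $U=(U_1,\dots,U_k):M\to\bR^k$ and smooth compactly supported functions $0\le\chi\le1$ such that
\begin{enumerate}
\item $\int\big((1-\chi)^2+|\nabla\chi|^2\big)d\mu\to0$ and $\int_{\supp\chi}|\nabla^2U|^2d\mu\to0$;
\item $\langle\nabla U_a,\nabla U_b\rangle\to\delta_{ab}$ uniformly on $\supp\chi$;
\item $\langle\nabla\ell,\nabla U_a\rangle-\frac12U_a\to0$ in probability;
\item the law of $U$ converges to $\gamma=(4\pi)^{-k/2}e^{-|y|^2/4}dy$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\zeta$ be a cutoff function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
\chi=\prod_{j=0}^k\zeta(\ell_j/L)\prod_{j=1}^k\zeta(|\nabla\varphi_j|^2/L).
\]
Its support is compact by Lemma \ref{evol}, and there $\mu\le e^{4L}\mu_{x^j,s}$. So for fixed $L$, on $\supp\chi$, the tensor $\nabla^2\varphi_j=\nabla^2\psi_{x^j}-\nabla^2\psi_{x^0}$ tends to zero in $L^2(\mu)$. Likewise, by Lemma \ref{stat}, the functions $w_{x^j}-\cE_{x^j}(s)$ and $(|\nabla\ell_j|^2-2L)_+$ tend to zero in $L^1(\mu)$ on $\supp\chi$. In particular $\int|\nabla\chi|^2d\mu\le C/L+o(1)$.

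Now let $L=L_i\to\infty$ so slowly that these limits persist and $\int|\nabla\chi|^2d\mu\to0$. Since $\chi=1$ on the set in \eqref{frame}, the Poincar\'e inequality gives $\chi\to1$ in $L^2(\mu)$.

Let $N$ be the matrix $(\langle\nabla\varphi_a,\nabla\varphi_b\rangle)$. For each smooth compactly supported function $\Phi$ of matrices, the gradient of $\chi\Phi(N)$ tends to zero in $L^2(\mu)$. Hence $\Var_\mu\Phi(N)\to0$. By \eqref{frame}, $N$ lies in a fixed compact set of positive definite matrices with probability at least $1/L_0$. So $N$ converges in probability to a constant positive definite matrix $N_\infty$.

Subtracting two copies of \eqref{w} gives
\[
w_{x^j}-w_{x^0}=2\langle\nabla\ell,\nabla\varphi_j\rangle-\varphi_j-|\nabla\varphi_j|^2-2\Delta\varphi_j .
\]
Thus $2\langle\nabla\ell,\nabla\varphi_j\rangle-\varphi_j$ converges in probability to a constant $b_j$. Set $U=N_\infty^{-1/2}(\varphi+b)$, and multiply $\chi$ by $\zeta(|N-N_\infty|^2/\varepsilon_i)$, where $\varepsilon_i\to0$ slowly. Then (1), (2) and (3) hold.

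By (3) and \eqref{e2}, the laws of $U$ are tight. For $\phi\in C_c^\infty(\bR^k)$, the integral of $\operatorname{div}(\chi\phi(U)\rho\nabla U_a)$ with respect to $m$ vanishes. So every limit law annihilates $\partial_a\phi-\frac12y_a\phi$, and this characterizes $\gamma$.
\end{proof}

\section{\label{VL}Volume lower bounds}

We first prove a converse to Proposition \ref{exist}.

\begin{proposition}\label{lower}
If there is a $k$-frame, then $V(R)\ge cR^k$ for all $R\ge1$.
\end{proposition}

\begin{proof}
By Lemma \ref{stat} and Proposition \ref{split}, we have $\ell\ge|\nabla\ell|^2-o(1)\ge\frac14|U|^2-o(1)$ in probability. Fix $R\ge1$ and consider the probability measure
\[
\omega=\Lambda^{-1}1_E\,e^{|U|^2/4}\mu,\qquad E=\{|U|\le R,\ \ell\ge\tfrac14|U|^2-1\}.
\]
By Proposition \ref{split}(4), the normalizing constant $\Lambda$ tends to $c(k)R^k$ with $c(k)>0$. Hence $D(\omega\|\mu)\le CR^2$ for large $i$, and by \eqref{tal} some ball of radius $CR$ carries half of $\omega$. Since $\omega\le e\Lambda^{-1}m$, this ball has volume at least $cR^k$. This proves the claim for large radii, and hence for all $R\ge1$.
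\end{proof}

For the rest of the paper, $\eta$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}\label{codim}
If there is an $(n-1)$-frame, then $\inf_MS\le0$ and there is an $n$-frame.
\end{proposition}

\begin{proof}
Near $\supp\chi$, orthonormalize $\nabla U_1,\dots,\nabla U_{n-1}$, and use the orientation to complete the result to an orthonormal frame $e_1,\dots,e_n$. Then $|\nabla e_a|\le C|\nabla^2U|$ for all $a$, including $a=n$.

Fix $\lambda>0$ and let $h=\chi\,\eta(\ell/\lambda)$. On $\{\ell\le2\lambda\}$ we have $m\le e^{2\lambda}\mu$. So $h$ is bounded in $W^{1,2}(m)$, and $\nabla e_a\to0$ in $L^2(m)$ on $\supp h$. We apply the integrated Bochner formula
\[
\int\Ric(Z,Z)\,dm=\int\big((\operatorname{div}Z)^2-\tr(\nabla Z\circ\nabla Z)\big)\,dm
\]
to $Z=he_a$. The two terms $(e_ah)^2$ cancel, and every other term contains a factor $\nabla e_a$. Summing over $a$ gives
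\begin{equation}\label{S0}
\int h^2S\,dm\to0 .
\end{equation}

By \eqref{e2}, we may assume that the law of $\ell$ converges to a probability measure $\beta$ on $\bR$. Then
\[
\int h^2dm\to A(\lambda):=\int\eta^2(t/\lambda)\,e^t\,d\beta(t),
\]
which is positive for large $\lambda$. So \eqref{S0} implies $\inf S\le0$.

The trace of $\Ric_f\ge\frac12$ reads $S+\Delta\psi+\Delta\ell\ge\frac n2$. Multiply by $h^2$ and integrate. Using \eqref{S0}, stationarity, Proposition \ref{split}(1) and then Lemma \ref{stat}, we obtain
\begin{align*}
\frac n2\int h^2dm&\le-\int\chi^2\,(\eta^2)'(\ell/\lambda)\,\frac{|\nabla\ell|^2}\lambda\,dm+o(1)\\
&\le-\int(\eta^2)'(\ell/\lambda)\,\frac\ell\lambda\,dm+o(1).
\end{align*}
In the limit, $\lambda A'(\lambda)\ge\frac n2A(\lambda)$. This is the differential inequality of \cite{CZ} in the reverse direction. It gives $A(\lambda)\ge2c\lambda^{n/2}$ for large $\lambda$.

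Thus for each large $\lambda$ there is an index $i$ for which the compact set $\{\ell\le2\lambda\}$ has $m$-measure at least $c\lambda^{n/2}$. The normalized volume $\omega$ on this set satisfies $H(\omega)\ge\frac n2\ln\lambda-C$ and $D(\omega\|\mu)\le2\lambda$. By \eqref{tal}, $W(\omega)\le C\lambda$. Proposition \ref{exist}, with $\kappa=n-\frac12$, now yields an $n$-frame.
\end{proof}

\section{\label{EG}Euclidean volume growth}

An $n$-frame gives regions that are almost Euclidean as seen by $\mu$. We will use one of them to construct a map of nonzero degree onto a large sphere, and then spread this map by the heat flow. The difficulty is that the degree is an integral with respect to the volume, so sets of small $\mu$-measure might contribute to it. The next lemma controls these sets. Given a frame, write $\mu^t=\mu_{x^0,s-t}=\rho^tm$, so that $\mu^tP_t=\mu$.

\begin{lemma}\label{light}
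Fix $t\in(0,1)$ and $\lambda>0$. For any sets $A=A_i$ contained in $\{P_t1_{\{\ell\le\lambda\}}\ge\frac13\}$,
\[
m(A)\le C(\lambda)\big(\mu^t(A)+\sqrt t\,\big)+o(1),
\]
where $C(\lambda)$ does not depend on $t$.
\end{lemma}

\begin{proof}
Let $q=2e^{t/2}$ and $\hat\rho=(P_t\sqrt\rho)^q$. By Lemma \ref{hyp}, $\int\hat\rho\,dm\le1$. By Jensen's inequality, $-\ln\hat\rho\le e^{t/2}P_t\ell$. By \eqref{der} and stationarity, $H(\mu)-H(\mu^t)\to0$. So \eqref{e1} gives
\[
\int\ln\frac{\rho^t}{\hat\rho}\,d\mu^t\le e^{t/2}H(\mu)-H(\mu^t)\le Ct+o(1).
\]
Pinsker's inequality remains true when the second measure has mass less than one. It gives $\int|\hat\rho-\rho^t|\,dm\le C\sqrt t+o(1)$. Finally, $\hat\rho\ge(\frac13e^{-\lambda/2})^4$ on $A$.
\end{proof}

\begin{proposition}\label{eucl}
If there is an $n$-frame, then $\Vol(B_p(R))\ge cR^n$ for all $R\ge1$.
\end{proposition}

\begin{proof}
We will choose a small number $t_0$, then a large number $L$, and finally a time $t\in[t_0,2t_0]$ and a large index $i$. Unless indicated, the constants in Steps 1--4 do not depend on these choices. We write $\|\cdot\|$ for the operator norm.

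\emph{Step 1: a map to the ball of radius $L$.}
Since $k=n$, Proposition \ref{split} shows that $\nabla(\ell-\frac14|U|^2)\to0$ in probability. Let $\Phi\in C_c^\infty(\bR)$ and $K>1$. By the uniform integrability of $|\nabla\ell|^2$, the gradient of $\chi\,\eta(|U|/K)\,\Phi(\ell-\frac14|U|^2)$ has $L^2(\mu)$ norm at most $C(\Phi)/K+o(1)$. The Poincar\'e inequality and tightness now show that $\ell-\frac14|U|^2$ converges in probability to a constant. So there is $c_0>0$ such that
\begin{equation}\label{ellU}
\ell<\tfrac14|U|^2+c_0\quad\text{with probability tending to }1.
\end{equation}

Let $e=(0,L)\in\bR^n\times\bR$. Define a $1$-Lipschitz map from $\bR^n$ onto the sphere of radius $L$ by
\[
\Pi(y)=\Big(L\sin\frac{|y|}L\cdot\frac y{|y|},\,-L\cos\frac{|y|}L\Big)\quad\text{for }|y|\le\pi L,
\]
and $\Pi(y)=e$ otherwise. With $\lambda=\frac14\pi^2L^2+c_0$, put
\[
G=e+\chi\,\eta(\ell/\lambda)\,(\Pi(U)-e).
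\]
Then $G$ is Lipschitz, $|G|\le L$, and $G=e$ outside the compact set $\{\ell\le2\lambda\}$, on which $m\le e^{2\lambda}\mu$. By \eqref{ellU}, $G-\Pi(U)\to0$ in probability. The term of $dG$ that contains $\eta'$ is supported in $\{\ell\ge\lambda,\ |U|\le\pi L\}$, which has probability $o(1)$. Using Proposition \ref{split} and uniform integrability again, we get
\begin{equation}\label{G0}
L-|G|\to0\quad\text{and}\quad(\|dG\|-1)_+\to0\qquad\text{in }L^2(\mu)\text{ and in }L^2(m).
\end{equation}

\emph{Step 2: smoothing.}
Let $G_t=P_tG=(F_t,h_t)\in\bR^n\times\bR$, and fix $t>0$. By Lemma \ref{hyp}, $P_t$ maps the two errors in \eqref{G0} to functions that tend to zero in $m$-measure. By \eqref{grad}, $(\|dG_t\|-1)_+$ is therefore uniformly bounded in $i$ and tends to zero in $m$-measure. By the $L^1$ Poincar\'e inequality, outside a set of $m$-measure $o(1)$,
\begin{equation}\label{G1}
\int|G-G_t(x)|\,d\mu_{x,t}\le C(n)\quad\text{and}\quad|G_t(x)|\ge L-C(n)-1 .
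\end{equation}
Use these facts at time $t/2$, and apply $P_{t/2}$ once more. Lemma \ref{UI}, together with \eqref{grad} and the $L^1$ Poincar\'e inequality, turns them into estimates that hold at every point. For large $i$,
\begin{equation}\label{G2}
\|dG_t\|\le1+o(1)\quad\text{and}\quad|G_t|\ge L-C_1\qquad\text{on }M .
\end{equation}

\emph{Step 3: the Jacobian of $F_t$.}
Let $y(t)=e^t\int|dF_t|^2d\mu^t$ for $0\le t<s$. The Bochner formula gives
\[
(\partial_t-\Delta_f)(e^t|dF_t|^2)\le-2e^t|\nabla^2F_t|^2 .
\]
The function $e^t|dF_t|^2$ is bounded and $P_t1=1$. Hence $y$ is nonincreasing, and
\[
y(1)+2\int_0^1\!\!\int|\nabla^2F_t|^2d\mu^t\,dt\le y(0)\le n+o(1).
\]
On the other hand, $2\int_0^se^{-t}y(t)\,dt$ is the sum of the variances under $\mu$ of the components of $F_0$. By Proposition \ref{split}(4), this sum converges as $i\to\infty$, and its limit tends to $2n$ as $L\to\infty$. So we can choose $L$, depending on $t_0$, such that for large $i$
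\[
y(1)\ge n-t_0^2,\qquad\int_0^1\Big(\int|\nabla^2F_t|^2d\mu^t+a_{x^0}(s-t)^2\Big)dt\le t_0^2 .
\]
By Fatou's lemma there are a fixed $t\in[t_0,2t_0]$ and a subsequence along which the last integrand is at most $2t_0$.

Let $\mathcal J$ be the Jacobian determinant of $F_t$. The singular values of $dF_t$ are at most $1+o(1)$ by \eqref{G2}, and $\int|dF_t|^2d\mu^t\ge n-Ct_0$. Hence $\int|1-|\mathcal J||\,d\mu^t\le Ct_0$. Also $|\nabla\mathcal J|\le C|\nabla^2F_t|$, so $\Var_{\mu^t}\mathcal J\le Ct_0$. After reversing the orientation if necessary,
\begin{equation}\label{Jac}
\mu^t\{\mathcal J<\tfrac12\}\le C\sqrt{t_0}.
\end{equation}

\emph{Step 4: the degree is not zero.}
For $\tau>0$ let $\Omega_\tau=\{h_\tau<0\}$. It is contained in $\{P_\tau1_{\{\ell\le2\lambda\}}\ge\frac12\}$, so it is bounded by Lemma \ref{loc}. By \eqref{G2}, $|F_t|\ge2$ on $\partial\Omega_t$ if $L$ is large. The degree of $F_t:\Omega_t\to\bR^n$ over the unit ball is thus a positive multiple of
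\[
\int_E\mathcal J\,dm,\qquad E=\{x\in\Omega_t:|F_t(x)|<1\}.
\]

We first bound the positive contribution from below. We have
\[
\iint|G-G_t(x)|^2d\mu_{x,t}\,d\mu^t(x)\le2t\int|dG|^2d\mu\le2nt+o(1).
\]
Moreover $|\Pi(U)+e|\le\frac14$ where $|U|\le\frac14$, and $E$ contains $\{|G_t+e|<1\}$. For small $t_0$, it follows from this and \eqref{Jac} that
\[
\mu^t(E\cap\{\mathcal J\ge\tfrac12\})\ge\tfrac12\gamma(\{|y|\le\tfrac14\}).
\]
Since $a_{x^0}(s-t)\le1$, \eqref{e2} bounds $\ln\rho^t$ in $L^2(\mu^t)$. Therefore
\begin{equation}\label{pos}
m(E\cap\{\mathcal J\ge\tfrac12\})\ge c_1>0 .
\end{equation}

Now consider the rest of $E$. By \eqref{G2}, $|G_t+e|\le C_1+2$ on $E$. By \eqref{G1} there is $C_2$ such that
\[
\mu_{x,t}\{|G+e|\le C_2\}\ge\tfrac12
\]
for all $x\in E$ outside a set of $m$-measure $o(1)$. For $L>C_2+1$, the set $\{|G+e|\le C_2\}$ lies in $\{\ell\le2\lambda\}$. Up to a set of $m$-measure $o(1)$, it therefore lies in $\{|U|\le2(C_2+1)\}$, and by \eqref{ellU} in $\{\ell\le\lambda_1\}$, where $\lambda_1=(C_2+1)^2+c_0$. By Lemma \ref{UI}, $P_t1_{\{\ell\le\lambda_1\}}\ge\frac13$ on $E$ outside a set of $m$-measure $o(1)$. The number $\lambda_1$ depends neither on $L$ nor on $t_0$. So Lemma \ref{light} and \eqref{Jac} give
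\[
m(E\cap\{\mathcal J<\tfrac12\})\le C\sqrt{t_0}+o(1).
\]
Since $|\mathcal J|\le2$, this and \eqref{pos} show that $\int_E\mathcal J\,dm>0$ when $t_0$ is small and $i$ is large.

\emph{Step 5: conclusion.}
Fix all the parameters, including $i$, and let $\tau\ge t$. By \eqref{G2}, \eqref{grad} and the $L^1$ Poincar\'e inequality,
\[
\|dG_\tau\|\le2e^{-(\tau-t)/2},\qquad|G_\tau|\ge L-C_1-C(n)\ge2,
\]
provided $L$ was chosen large enough. By Lemma \ref{loc}, $\Omega_\tau\subset B_p(Ce^{\tau/2})$ with $C$ independent of $\tau$. By homotopy invariance, $F_\tau:\Omega_\tau\to\bR^n$ has nonzero degree over the unit ball for every $\tau\ge t$. In particular its image contains that ball. The area formula gives
\[
\Vol(B_p(Ce^{\tau/2}))\ge\Vol(\Omega_\tau)\ge c\,e^{n\tau/2},
\]
which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The normalized volume $\omega$ on $B_x(R)$ satisfies $W(\omega)\le4R^2$ and $H(\omega)=\ln m(B_x(R))$. By \eqref{MWvol} and Proposition \ref{exist}, there is a $1$-frame. Let $k\le n$ be the largest size of a frame.

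Proposition \ref{lower} gives $V(R)\ge cR^k$. If $V(R_i)>R_i^{k+\varepsilon}$ for some $\varepsilon>0$ and $R_i\to\infty$, then Proposition \ref{exist} would give a $(k+1)$-frame. Since $V$ is nondecreasing, this proves (1). Proposition \ref{codim} shows that $k\ne n-1$ and proves (3). Proposition \ref{eucl} proves (2).
\end{proof}

We finish with the examples, which also show that the supremum over centers is needed in Theorem \ref{A}(1).

\begin{proof}[Proof of Theorem \ref{B}]
The dichotomy follows from Theorem \ref{A} and \eqref{MWvol}. The Gaussian soliton and the shrinking cylinders realize the integer values of $\alpha$. For the other values write $\alpha=1+l+\beta$, where $0\le l\le n-4$ is an integer and $0<\beta<1$, and let $q=n-l-2\ge2$. Taking a product with the Gaussian soliton $\bR^l$ preserves \eqref{C}. So it is enough to find an example of dimension $q+2$ with growth $R^{1+\beta}$.

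Choose an integer $j$ with $2j\beta\le2j-1$. The function
\[
\Phi(a,b,z)=|z|^2+a^{-1}+b^{2j}a^{-2j\beta},\qquad(a,b,z)\in(0,\infty)\times\bR\times\bR^{q+1},
\]
is smooth and convex, with infimum $0$. Hence $\Sigma=\{\Phi=1\}$ is a smooth, complete, noncompact convex hypersurface of $\bR^{q+3}$. Each tangent space meets the factor $\bR^{q+1}$ in a subspace of dimension at least two, on which the second fundamental form equals $2/|\nabla\Phi|$. So two principal curvatures are at least $2/|\nabla\Phi|$. If $X$ is the position vector and $\mathbf n$ the outer normal, then
\[
\langle X,\mathbf n\rangle=\frac{2|z|^2-a^{-1}+2j(1-\beta)b^{2j}a^{-2j\beta}}{|\nabla\Phi|}\le\frac{2j}{|\nabla\Phi|}.
\]
On the rescaled hypersurface $M=j^{-1/2}\Sigma$, two principal curvatures are therefore at least $\langle X,\mathbf n\rangle$.

Let $f=\frac14|X|^2$ on $M$. Then $|\nabla f|^2\le f$. By the Gauss equation, the eigenvalues of $\Ric_f-\frac12g$ are
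\[
\kappa_a\Big(\sum_{b\ne a}\kappa_b-\tfrac12\langle X,\mathbf n\rangle\Big)\ge0,
\]
where $\kappa_a\ge0$ are the principal curvatures. So \eqref{C} holds.

For large $R$, the convex body $\{\Phi\le1,\ a\le R\}$ lies between two boxes with sides comparable to $R,R^\beta,1,\dots,1$. Surface area is monotone under inclusion of convex bodies, and the flat face $\{a=R\}$ has area $O(R^\beta)$. Hence $\Sigma\cap\{a\le R\}$ has volume comparable to $R^{1+\beta}$. On $\Sigma$ we have $|X|\asymp a$, and on $M$ we have $r=|X|+O(1)$ by \eqref{MWf}. It follows that $\Vol(B_p(R))\asymp R^{1+\beta}$.
\end{proof}

\end{document}
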